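\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Long time asymptotics of many-mode Kimura diffusions\\ and universality in disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}
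\maketitle
\tableofcontents

\begin{abstract}
Reflection by a long disordered wire, or by a disordered edge between topological insulators, is described by a degenerate diffusion on a matrix ball. For three modes it gives a mixed-type Kimura diffusion on a triangle. We find its long time behavior when the number of modes is large and the coupling coefficients are comparable but otherwise arbitrary. The couplings affect the limit through one explicit length only. In units of this length, the smallest Lyapunov exponents form an arithmetic progression and the transmission eigenvalues converge to a process that depends only on the symmetry class and the topological index. This proves the predictions of Dorokhov--Mello--Pereyra--Kumar theory for thick wires without its isotropy hypothesis. For the anisotropic Anderson model on a wide strip with all channels open, we deduce the exact weak-disorder asymptotics of the localization length, the limit law of the conductance, and universal conductance fluctuations.

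\noindent\textbf{Key Words:} Degenerate Diffusion Operators; Long Time Asymptotics; Lyapunov Exponents; DMPK Equation; Topological Insulators.

\noindent\textbf{MSC}: 60J70, 60B20, 37H15, 82B44.
\end{abstract}

\section{Introduction}

This paper determines how a disordered wire with many propagating modes approaches total reflection as its length $t$ grows.

Consider $N_+$ right-moving and $N_-=N$ left-moving modes, and let $\sigma_j=\pm1$ be the direction of mode $j$. We write $D_z$ for the diagonal matrix with diagonal $z$. In the diffusion approximation \cite{Bal,FGPS}, the transfer matrix of the slab $[0,t]$ solves the Stratonovich equation
\begin{equation}\label{eq:M}
dM=iD_\sigma\circ dW\,M,\qquad M(0)=1,\qquad W=\begin{pmatrix}W_+&B\\ B^*&W_-\end{pmatrix},
\end{equation}
where $W$ is a centered Brownian motion in the Hermitian matrices. We treat the three symmetry classes $\beta$ of Table \ref{tab}, which also defines the parameters $m,\nu,\vartheta$. The integer $m$ counts the topologically protected modes.

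\begin{assumption}\label{ass}
When $\beta=1,4$, we have $W_-=W_+^T$ and $B^T=\vartheta B$. Apart from these relations and $W=W^*$, the off-diagonal entries of $W$ are independent, rotation invariant, complex Brownian motions. The diagonal of $W$ is independent of them and may be correlated. For some $\Lambda\ge1$, the coupling coefficients $\gamma_{jk}=\E|W_{jk}(1)|^2$ satisfy
\[
\frac1{\Lambda N}\le\gamma_{jk}\le\frac\Lambda N .
\]
The lower bound is not required on the diagonal of $W$, nor on the diagonal of $B$ when $\beta=4$.
\end{assumption}

\begin{table}[h]
\centering
\begin{tabular}{ccccccc}
$\beta$&time reversal&$N_+$&$m$&$\nu$&$\vartheta$&$\lim_N\xi\lambda_a$\\ \midrule\midrule
2&none&$N+m$&any $m\ge0$&1&0&$a-\frac12+\frac m2$\\[2pt]
1&even&$N$&0&1&1&$a$\\[2pt]
4&odd&$N$&$N\bmod 2$&2&$-1$&$a-\frac34+\frac m2$\\ \midrule\midrule
\end{tabular}
\caption{The three classes and their limiting Lyapunov spectra.}\label{tab}
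\end{table}

The reflection matrix $r=M_{+-}M_{--}^{-1}$ is a diffusion in the ball $\|r\|<1$, with coefficients that degenerate at the boundary. The matrix $1-rr^*$ has the eigenvalue $1$ with multiplicity $m$. Its other eigenvalues $T_1>T_2>\cdots$, each of multiplicity $\nu$, are the \emph{transmission eigenvalues}. Their sum $g=\sum_aT_a$ is the conductance of the unprotected modes.

For $\beta=2$ and $N=m=1$, the pair $(x,y)=(|r_1|^2,|r_2|^2)$ is a diffusion on a triangle, generated by
\begin{align*}
L={}&\gamma_{12}\big[xy\,\varphi_3\otimes\varphi_3:\nabla^2+(y-x)\varphi_3\cdot\nabla\big]
+\gamma_{23}\big[y\,\varphi_2\otimes\varphi_2:\nabla^2+(y-1)\varphi_2\cdot\nabla\big]\\
&+\gamma_{13}\big[x\,\varphi_1\otimes\varphi_1:\nabla^2+(x-1)\varphi_1\cdot\nabla\big]
\end{align*}
with $\varphi_1=(x-1,y)$, $\varphi_2=(x,y-1)$, $\varphi_3=(1,-1)$. This is the mixed-type Kimura operator that motivates the work of Bal, Chen and Wang \cite{BCW}. They prove exponential convergence to an invariant measure on the tangent edge, where $g=1-x-y$ vanishes. For general $N$ the tangent edge becomes the set $\{r^*r=1\}$. We ask at what rate, and with what statistics, this set is approached. The answer involves one number.

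\begin{definition}
Let $G$ be the symmetric matrix with off-diagonal entries $\gamma_{jk}$ and zero row sums. Let $\sigma^\circ$ be $\sigma$ minus its mean. We set
\begin{equation}\label{eq:xi}
\xi=\nu^{-1}\big\langle\sigma^\circ,(-G)^{-1}\sigma^\circ\big\rangle .
\end{equation}
\end{definition}

The length $\xi$ is of order $N$. Our first result, Theorem \ref{thm:lyap}, concerns the Lyapunov exponents $\lambda_a=-\lim_t\frac1{2t}\log T_a(t)$. For each fixed $a$,
\[
\xi\lambda_a\longrightarrow a-1+\frac1\beta+\frac m2\qquad\text{as }N\to\infty .
\]
Thus $g$ decays almost surely at the exponential rate $(m+2/\beta+o(1))/\xi$.

Our second result, Theorem \ref{thm:main}, describes the whole crossover from conduction to localization. The sequence $(T_a(\xi s))_{a\ge1}$ converges in $\ell^1$ to a process $\cT(s)$ that depends only on $(\beta,m)$. As $s\to0$, the limiting conductance minus $1/s$ becomes Gaussian with variance $2/(15\beta)$; see Proposition \ref{prop:ucf}. Ohm's law and universal conductance fluctuations therefore hold, as $N\to\infty$ and then $s\to0$, for all couplings allowed by Assumption \ref{ass}.

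Theorem \ref{thm:anderson} transfers both results to the Anderson model on a strip. There the disorder tends to zero before the width tends to infinity. The transverse hopping is also weaker than the longitudinal one, so that every channel propagates with a velocity bounded below. Evanescent channels, and the other order of limits, are not treated.

\medskip

These statements have long been predicted. Dorokhov \cite{Dor} and Mello, Pereyra and Kumar \cite{MPK} obtained a closed equation (DMPK) for the $T_a$ by assuming that backscattering is isotropic, that is, invariant in law under unitary changes of the modes; see the review \cite{Bee}. The belief that isotropy is irrelevant in thick wires rests on the nonlinear sigma model \cite{EL,BF}, which was applied to edges with protected modes in \cite{KSO}.

On the mathematical side, limits of the form \eqref{eq:M} were derived from the Anderson model by Bachmann and De Roeck \cite{BD} and by Valk\'o and Vir\'ag \cite{VV}. These limits are not isotropic. Bachmann, Butz and De Roeck \cite{BBD} derived the DMPK equation from a microscopic model whose limit is isotropic, and deduced Ohm's law and universal conductance fluctuations from that equation. Equidistant Lyapunov spectra were obtained under a random phase hypothesis in \cite{RS,LSS}. For the Anderson strip itself, Schulz-Baldes \cite{SB} proved an upper bound of the correct order on the weak-disorder localization length. To our knowledge, neither the constant nor the limit law had been established without isotropy.

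Without isotropy, the equation for the $T_a$ has coefficients that depend on the singular vectors of $r$ \cite{CB,MK}. These vectors do not become uniformly distributed. We show instead that the vectors of all open channels quickly acquire a common intensity profile, given by a classical half-space transport problem, while the eigenvalues move on the much longer scale $N$. A monotone coupling and a sum rule for $g$ then identify the limit.

\medskip

The paper is organized as follows. Section \ref{sec:sde} derives the stochastic equations. Section \ref{sec:inv} constructs the intensity profiles and proves convergence to them. The Lyapunov exponents are computed in section \ref{sec:lyap} and the limit process is identified in section \ref{sec:limit}. Section \ref{sec:and} treats the Anderson model. Moment estimates are collected in the Appendix.

\section{The diffusion of scattering matrices}\label{sec:sde}

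Throughout, $\beta,m,\Lambda$ are fixed and $N$ is large. Constants $C$ may depend on $\beta,m,\Lambda$ and on any fixed index $a$, $n$ or exponent $p$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the $L^p(\PP)$ norm, and $\F_t$ for the filtration. We set
\[
h=(\log N)^{1/2}.
\]

\subsection{It\^o equations}

Since $M^*D_\sigma M=D_\sigma$, the transmission matrices $\tau_-=M_{--}^{-1}$ and $\tau_+=(M_{++}-rM_{-+})^*$ satisfy
\[
K_-:=\tau_-^*\tau_-=1-r^*r,\qquad K_+:=\tau_+^*\tau_+=1-rr^* .
\]
Let $\iota_\pm$ be the inclusions of the two groups of modes, and put $P=(1\ \ r)$ and $Q=\binom r1$. By \eqref{eq:M},
\begin{equation}\label{eq:strat}
dr=iP\circ dW\,Q,\qquad d\tau_-=i\tau_-\iota_-^*\circ dW\,Q,\qquad d\tau_+^*=iP\circ dW\,\iota_+\tau_+^* .
\end{equation}
Transposition of these equations exchanges the roles of $+$ and $-$, so we give computations for one sign only. For $\beta=1,4$ we have $r^T=\vartheta r$, and hence $K_+=K_-^T$.

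Let $\hat W$ be an independent copy of $W(1)$, and let $\hat\E$ average over $\hat W$ only. Put $\cS(X)=\hat\E[\hat WX\hat W]$ and let $\Gamma$ be the diagonal part of $-G$. Assumption \ref{ass} gives
\begin{equation}\label{eq:cov}
\big\|\cS(X)-D_{(G+\Gamma)\operatorname{diag}X}\big\|\le\frac{C\|X\|}{\sqrt N},\qquad
\hat\E|u^*\hat Ww|^2\le\frac CN|u|^2|w|^2 .
\end{equation}
Indeed, the remaining contractions in $\cS(X)$ come from time reversal and from the diagonal of $W$. Each rearranges the entries of $X$ and multiplies them by numbers of size at most $\Lambda/N$. Its Hilbert--Schmidt norm is thus at most $\Lambda\|X\|_{HS}/N$.

Let $R_{jk}=|r_{jk}|^2$, and define
\begin{gather*}
F(R)=G_{+-}+G_{++}R+RG_{--}+RG_{-+}R,\\
L_-(R)=G_{--}+G_{-+}R,\qquad L_+(R)=G_{++}+G_{+-}R^T .
\end{gather*}
A \emph{row solution from time $t_0$} is a process $v(t)=c\,\tau_\pm(t)$, $t\ge t_0$, where $c$ is an $\F_{t_0}$-measurable row vector.

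\begin{lemma}\label{lem:ito}
Let $z$ be a real vector with $|z|_\infty\le1$, and let $v,v'$ be row solutions with the same sign. Then
\begin{align}
d(Rz)_j&=\big[(F(R)z)_j+O(N^{-1/2})\big]dt+d\mathcal N,\label{eq:R}\\
d(vD_zv'^*)&=\big[vD_{L_\pm(R)z}v'^*+O(N^{-1/2})|v||v'|\big]dt+d\mathcal N',\label{eq:v}
\end{align}
where the brackets of the martingales grow at rates at most $C/N$ and $C|v|^2|v'|^2/N$. The analogue of \eqref{eq:R} holds for $R^T$. Moreover, without error term,
\begin{equation}\label{eq:Y}
d(\tau_-\tau_-^*)=i\tau_-(dB^*r-r^*dB)\tau_-^*-\tau_-\hat\E[\hat B^*K_+\hat B]\tau_-^*\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Put $X=Q\iota_-^*+\iota_+P=\left(\begin{smallmatrix}1&2r\\0&1\end{smallmatrix}\right)$. The It\^o drifts of $r$ and $\tau_-$ are $-\frac12P\cS(X)Q$ and $-\frac12\tau_-\iota_-^*\cS(X)Q$, and $\cS(X)=\Gamma+O(N^{-1/2})$. The covariation terms in $d(rD_zr^*)$ and $d(vD_zv'^*)$ are
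\[
P\,\cS(QD_zQ^*)P^*dt\qquad\text{and}\qquad v\iota_-^*\cS(QD_zQ^*)\iota_-v'^*dt .
\]
The diagonal of $QD_zQ^*$ is $\binom{Rz}z$, and that of $PD_yP^*$ is $y_++Ry_-$. So \eqref{eq:cov} gives \eqref{eq:R} and \eqref{eq:v}.

The block $\hat B$ is independent of $\hat W_\pm$, and $e^{i\theta}\hat B$ has the law of $\hat B$. Hence
\[
\cS(X)_{-+}=0,\qquad\cS(X)_{--}=\hat\E[\hat B^*\hat B+\hat W_-^2],\qquad\cS(QQ^*)_{--}=\hat\E[\hat B^*rr^*\hat B+\hat W_-^2].
\]
This gives the drift in \eqref{eq:Y}. The terms in $dW_-$ cancel in the martingale part.
\end{proof}

\subsection{Transmission eigenvalues}

The covariance of the backscattering block is
\begin{equation}\label{eq:C}
\cC(X,Y)=\hat\E\tr(\hat B^*X\hat BY)=\sum_{j,k}(G_{+-})_{jk}X_{jj}Y_{kk}+\vartheta\sum_{j\ne k}(G_{+-})_{jk}X_{jk}Y_{jk}.
\end{equation}
The isotropic model is the one with covariance
\begin{equation}\label{eq:C0}
\cC^0(X,Y)=\tr X\tr Y+\vartheta\tr(XY^T).
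\end{equation}

The map $B\mapsto B+rB^*r$ is invertible when $\|r\|<1$. So $r$ is a smooth elliptic diffusion in the open ball of rectangular, symmetric or antisymmetric matrices. The matrices whose singular values vanish or coincide more than the class requires form finitely many submanifolds of codimension at least two. An elliptic diffusion does not hit such submanifolds at positive times \cite{Ram}. Hence $1>T_1>T_2>\dots>0$ for all $t>0$, almost surely.

Write $T_a=\cosh^{-2}x_a$ with $x_a>0$. The singular values of $M$ different from $1$ are then $e^{\pm x_a}$. Put $T_0=1$ and let $\Pi_a^\pm$ be the spectral projection of $K_\pm$ for $T_a$, $a\ge0$. Define the nonnegative coefficients
\[
p_{ab}=\nu^{-1}\cC(\Pi_a^+,\Pi_b^-),\qquad c_{a0}=p_{a0}+p_{0a},\qquad c_{ab}=\tfrac12(p_{ab}+p_{ba})\quad(a,b\ge1).
\]
For $a\ge1$, choose measurably a unit vector $w_a$ in the range of $\Pi_a^-$, and let $u_a=rw_a/|rw_a|$.

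\begin{lemma}\label{lem:eig}
Let $d\cM_a=-\operatorname{Im}(u_a^*dB\,w_a)$. Then $d\langle\cM_a\rangle=\frac12c_{aa}dt$ and, for $t>0$,
\begin{gather}
dx_a=d\cM_a+U_a(x;c)\,dt,\label{eq:x}\\
2U_a(x;c)=c_{a0}\coth x_a+c_{aa}\coth2x_a+\sum_{b\ge1,\,b\ne a}c_{ab}\big[\coth(x_a-x_b)+\coth(x_a+x_b)\big].\nonumber
\end{gather}
\end{lemma}

\begin{proof}
The block $\Pi_a^+\hat B\Pi_a^-$ is a scalar multiple of $r\Pi_a^-$. This is clear when $\nu=1$. When $\nu=2$ it holds because $w^T\hat Bw'$ and $w^Trw'$ are antisymmetric forms on the same plane. Therefore $\hat\E|u_a^*\hat Bw_a|^2=c_{aa}$, which gives the bracket.

Apply second order perturbation theory to \eqref{eq:Y}, for the mean of the $\nu$ eigenvalues equal to $T_a$. The martingale part of $dT_a$ is $-2T_a\sqrt{1-T_a}\,d\cM_a$. The drift is
\[
-T_a\sum_{b\ge0}T_bp_{ba}+\sum_{b\ge0,\,b\ne a}T_aT_b\frac{(1-T_a)p_{ab}+(1-T_b)p_{ba}}{T_a-T_b}.
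\]
Collecting the terms in $p_{ba}$, we obtain
\begin{equation}\label{eq:T}
dT_a=-2T_a\sqrt{1-T_a}\,d\cM_a+\Big[-c_{a0}T_a-c_{aa}T_a^2+\sum_{b\ge1,\,b\ne a}2c_{ab}\frac{T_aT_b(1-T_a)}{T_a-T_b}\Big]dt .
\end{equation}
The function $T=\cosh^{-2}x$ satisfies $T'=-2T\sqrt{1-T}$ and $T''=4T-6T^2$. It\^o's formula now gives \eqref{eq:x}.
\end{proof}

\section{Invariant distributions of the modes}\label{sec:inv}

In this section we show that $\cC$ is close to a multiple of $\cC^0$ on the open channels. We use Doeblin's estimate in the following form. Let $A$ be a matrix of size at least $N$ with zero row sums and off-diagonal entries at least $1/(\Lambda N)$. Then there is a unique probability vector $f$ with $A^Tf=0$, and
\begin{equation}\label{eq:doeblin}
|e^{tA}z-(f\cdot z)\one|_\infty\le2e^{-t/\Lambda}|z|_\infty .
\end{equation}

\subsection{The transport equation}

The Riccati equation $\dot R=F(R)$ is classical in radiative transfer \cite{Cha} and in the Wiener--Hopf theory of Markov chains \cite{Rog}. We need estimates that are uniform in $N$. Let $\Phi_t$ be its flow. Let $\mathcal R$ be the set of nonnegative $N_+\times N$ matrices whose row and column sums are at most $1$. Set $e_+=\one-R\one$ and $e_-=\one-R^T\one$.

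\begin{lemma}\label{lem:flow}
The flow preserves $\mathcal R$. There is $R_*\in\mathcal R$ with $F(R_*)=0$ and $R_*^T\one=\one$ such that
\[
\sum_{j,k}\big|(\Phi_h(R)-R_*)_{jk}\big|\le\frac{CN}h\qquad\text{for all }R\in\mathcal R .
\]
\end{lemma}

\begin{proof}
On nonnegative matrices, $F(R)_{jk}$ is nondecreasing in each entry other than $R_{jk}$, and $F(0)\ge0$. So the flow preserves nonnegativity and the entrywise order. From $G\one=0$ we get
\begin{equation}\label{eq:e}
\dot e_\pm=L_\pm(R)^Te_\pm,\qquad L_\pm(R)\one=-G_{\pm\mp}e_\mp .
\end{equation}
The off-diagonal entries of $L_\pm$ are positive, so $e_\pm$ stay nonnegative and $\mathcal R$ is preserved. Since $|e_+|_1=|e_-|_1+N_+-N$,
\[
\frac d{dt}|e_-|_1=-e_-^TG_{-+}e_+\le-\frac{|e_-|_1(|e_-|_1-1)}{\Lambda N}.
\]
Hence the entries of $\Phi_h(0)$ add up to at least $N-1-\Lambda N/h$.

The matrices $\Phi_t(0)$ increase to a fixed point $R_*$. Both $R_*$ and $\Phi_h(R)$ dominate $\Phi_h(0)$ and have total mass at most $N$, which proves the estimate. At $R_*$, \eqref{eq:e} shows that each of $e_\pm$ is zero or strictly positive, and that $e_-^TG_{-+}e_+=0$. As $|e_+|_1\ge|e_-|_1$, we conclude that $e_-=0$.
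\end{proof}

By \eqref{eq:e}, the row sums of $A_+:=L_+(R_*)$ vanish and those of $L_-(R_*)$ are $O(1/N)$. Let $A_-$ be $L_-(R_*)$ with its diagonal corrected so that the row sums vanish. Let $f_\pm$ be the invariant probability vectors of $A_\pm$. These are the intensity profiles announced in the introduction. The off-diagonal entries of $A_\pm$ lie between $1/(\Lambda N)$ and $2\Lambda/N$, so $|f_\pm|_\infty\le C/N$.

\begin{lemma}\label{lem:kappa}
We have $N/C\le\xi\le CN$, and $\kappa:=f_+^TG_{+-}f_-$ satisfies $\nu\xi\kappa=1+O(1/N)$.
\end{lemma}

\begin{proof}
On vectors of mean zero, the form $-\langle\chi,G\chi\rangle=\frac12\sum\gamma_{jk}(\chi_j-\chi_k)^2$ is comparable to $|\chi|^2$. This gives the bounds on $\xi$.

Let $\chi$ have mean zero and solve $G\chi=\sigma^\circ$. Then $|\chi|\le C\sqrt N$, and the equation itself gives $|\chi|_\infty\le C$. Put $y=\chi_+-R_*\chi_-$, so that $\one\cdot y=\sigma\cdot\chi=-\nu\xi$. Apply $(1\ \ R_*)$ and $(0\ \ 1)$ to the equation and use $F(R_*)=0$:
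\[
A_+^Ty=\sigma_+^\circ+R_*\sigma_-^\circ,\qquad G_{-+}y+L_-(R_*)\chi_-=\sigma_-^\circ .
\]
The first right-hand side has $\ell^1$ norm at most $2m$. The dual form of \eqref{eq:doeblin} therefore gives $|y+\nu\xi f_+|_1\le C$. Pairing the second equation with $f_-$ yields $-\nu\xi\kappa=-1+O(1/N)$.
\end{proof}

\subsection{Convergence to the invariant distributions}

\begin{lemma}\label{lem:R}
Let $t\ge h$ and let $z$ be deterministic with $|z|_\infty\le1$. Then
\[
N^{-1}|(R(t)-R_*)z|_1\le C/h+\omega,\qquad\E[\omega^p\mid\F_{t-h}]^{1/p}\le CN^{-1/3},
\]
for every $p\ge2$. The same holds for the transposed matrices.
\end{lemma}

\begin{proof}
Condition on $\F_{t-h}$ and move the origin of time to $t-h$. Let $\bar R(u)=\Phi_u(R(0))$ and $\Delta=R-\bar R$. Let $\phi(u)$ be the supremum of $\|(\Delta(u)z)_j\|_p$ over $j$ and deterministic $z$ with $|z|_\infty\le1$. We have
\[
F(R)-F(\bar R)=L_+(R)^T\Delta+\Delta L_-(\bar R).
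\]
The entries of $L_+(R)$ are bounded in modulus by $C\delta_{jk}+C/N$. The vector $L_-(\bar R)z$ is deterministic and bounded by $C$. So \eqref{eq:R} and the Burkholder inequality give
\[
\phi(u)\le C\int_0^u\phi+ChN^{-1/2},\qquad u\le h .
\]
Thus $\phi(h)\le Che^{Ch}N^{-1/2}\le CN^{-1/3}$. Take $\omega=N^{-1}|\Delta(h)z|_1$ and use Lemma \ref{lem:flow}.
\end{proof}

Let $\mathcal Z_\pm$ consist of the rows of $NG_{\mp\pm}$ and the coordinate vectors. It has at most $CN$ elements, each bounded by $\Lambda$. For $z\in\mathcal Z_\pm$ put $\tilde z=z-(f_\pm\cdot z)\one$. For row vectors $v,v'$ set
\[
\delta(v,v')=\max_{z\in\mathcal Z_\pm}|vD_{\tilde z}v'^*| .
\]
The next estimate is the main step. It holds whatever the state of the system at time $t-2h$.

\begin{proposition}\label{prop:equi}
Let $t\ge2h$ and let $v,v'$ be row solutions from time $t-2h$, with the same sign. Then
\[
\E\big[\delta(v(t),v'(t))^2\mid\F_{t-2h}\big]^{1/2}\le\frac Ch\,|v(t-2h)|\,|v'(t-2h)| .
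\]
\end{proposition}

\begin{proof}
Condition on $\F_{t-2h}$ and normalize both vectors at that time. By Lemma \ref{lem:mom}, $V=\sup_{[t-2h,t]}|v||v'|$ is bounded in every $L^p$.

Fix $z\in\mathcal Z_-$. For $t-h\le u\le t$ let $z_u=e^{(t-u)A_-}\tilde z$, so that $|z_u|_\infty\le Ce^{-(t-u)/\Lambda}$. By \eqref{eq:v}, the drift of $vD_{z_u}v'^*$ is at most
\[
V\big(|(L_-(R(u))-A_-)z_u|_\infty+CN^{-1/2}|z_u|_\infty\big)
\le CV\big(N^{-1}|(R(u)-R_*)z_u|_1+N^{-1/2}|z_u|_\infty\big)
\]
in modulus. Its martingale part has total bracket at most $CV^2/N$. Its value at $u=t-h$ is at most $CVe^{-h/\Lambda}$. Integrating in $u$ and applying Lemma \ref{lem:R} with $p=8$, we find
\[
|v(t)D_{\tilde z}v'(t)^*|\le CV/h+\omega_z,\qquad\|\omega_z\|_4\le CN^{-1/3}.
\]
Finally, $\|\max_z\omega_z\|_4\le CN^{1/4-1/3}\le C/h$.
\end{proof}

Let $\cV_n^\pm$ be the range of $\Pi_0^\pm+\dots+\Pi_n^\pm$. Let $\eta_n(t)$ be the supremum of $\delta(u^*,u'^*)$ over both signs and all unit vectors $u,u'\in\cV_n^\pm$. Note that $\eta_n\le2\Lambda$. For $1\le a,b\le n$ define
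\[
c^0_{a0}=m,\qquad c^0_{aa}=\frac2\beta,\qquad c^0_{ab}=1\quad(a\ne b),\qquad\Sigma_{ab}=\xi\,\frac{d\langle\cM_a,\cM_b\rangle}{dt}.
\]

\begin{lemma}\label{lem:coef}
Let $X,Y$ be contractions supported on $\cV_n^+,\cV_n^-$. Each of the two terms of \eqref{eq:C}, multiplied by $\nu\xi$, differs from the corresponding term of \eqref{eq:C0} by at most $C(\eta_n+1/N)$. In particular, for indices up to $n$,
\[
|\xi c-c^0|+\|\Sigma-\beta^{-1}\|\le C(\eta_n+1/N).
\]
\end{lemma}

\begin{proof}
It suffices to take $X=uu'^*$ and $Y=ww'^*$ with unit vectors. Uniformly in $j$,
\[
\sum_k(G_{+-})_{jk}w_k\bar w_k'=(G_{+-}f_-)_j\,w'^*w+O(\eta_n/N).
\]
The vector $NG_{+-}f_-$ is a convex combination of elements of $\mathcal Z_+$. Summing against $u_j\bar u_j'$ therefore gives $\kappa\tr X\tr Y+O(\eta_n/N)$, and Lemma \ref{lem:kappa} applies.

When $\vartheta\ne0$, complex conjugation exchanges $\cV_n^+$ and $\cV_n^-$. The second sum in \eqref{eq:C} is the first one for the vectors $(u,\bar w,\bar u',w')$, with the terms $j=k$ removed. These terms total at most $\frac\Lambda N\max_j|w_jw_j'|\le\frac CN(\eta_n+1/N)$, because $\mathcal Z_-$ contains the coordinate vectors.

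For the last assertion, note that $\cC^0(\Pi_a^+,\Pi_b^-)=\tr\Pi_a^+\tr\Pi_b^-+\vartheta\nu\delta_{ab}$ unless $a=b=0$. We have $1+\vartheta/\nu=2/\beta$ and $\tr\Pi_0^++\tr\Pi_0^-=\nu m$. Finally $\Sigma_{ab}=\frac\xi2\operatorname{Re}\cC(u_bu_a^*,w_aw_b^*)$, and $\cC^0$ vanishes on this pair when $a\ne b$.
\end{proof}

\section{Exponential convergence to the tangent boundary}\label{sec:lyap}

We use the theorem of Guivarc'h--Raugi and Goldsheid--Margulis \cite[Theorem 10.9]{BQ}. It states that for a Zariski dense law with finite first moment on a connected real semisimple algebraic group, the Lyapunov vector lies in the open Weyl chamber.

The directions $B$ in \eqref{eq:M} generate $\mathfrak{su}(N+m,N)$, $\mathfrak{sp}(2N,\mathbb R)$ or $\mathfrak{so}^*(2N)$. So the theorem applies to the law of $M(1)$, modulo scalars. Almost surely,
\begin{equation}\label{eq:simple}
x_a(t)/t\to\lambda_a,\qquad0<\lambda_1<\lambda_2<\cdots .
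\end{equation}
We now compute these rates.

\begin{theorem}\label{thm:lyap}
Under Assumption \ref{ass}, for every fixed $a\ge1$,
\[
\Big|\xi\lambda_a-\Big(a-1+\frac1\beta+\frac m2\Big)\Big|\le\frac C{\sqrt{\log N}} .
\]
\end{theorem}

\begin{proof}
Fix $N$. By \eqref{eq:simple}, every $\coth$ in \eqref{eq:x} tends to $\pm1$. The coefficients are bounded and $\cM_a(t)/t\to0$. Hence, almost surely,
\[
\lambda_a=\lim_{t\to\infty}\frac1t\int_0^t\Big(\frac{c_{a0}+c_{aa}}2+\sum_{1\le b<a}c_{ab}\Big)du .
\]
Take expectations. By Lemma \ref{lem:coef}, it suffices to prove that $\limsup_{t\to\infty}\E\,\eta_a(t)\le C/h$.

Fix a sign and let $k=\dim\cV_a^\pm$. Let $\Theta$ be a $k\times N_\pm$ standard complex Gaussian matrix, independent of $W$, and include it in $\F_0$. Let $\mathcal E(t)$ be the range of $(\Theta\tau_\pm(t))^*$. In the basis of left singular vectors of $\tau_\pm(t)$, the matrix $\Theta$ is still standard Gaussian. In particular, the inverse of its first $k\times k$ block has a law independent of $t$. Since $T_{a+1}/T_a\to0$, the distance between $\mathcal E(t)$ and $\cV_a^\pm(t)$ tends to $0$ in probability as $t\to\infty$. We may therefore replace $\cV_a^\pm$ by $\mathcal E$ in the definition of $\eta_a$.

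Orthonormalize the rows of $\Theta\tau_\pm$ at time $t-2h$. This produces row solutions $v_1,\dots,v_k$ whose adjoints span $\mathcal E(t)$. By Lemma \ref{lem:mom}, for large $t$ their Gram matrix at time $t$ is at least $\frac12$, outside an event of probability $C(h/N)^{1/2}$. When it is, any unit vectors $u,u'\in\mathcal E(t)$ satisfy
\[
\delta(u^*,u'^*)\le2\sum_{i,j}\delta(v_i(t),v_j(t)).
\]
By Proposition \ref{prop:equi}, the expectation of the right-hand side is at most $C/h$.
\end{proof}

\section{Long time behavior on the scale $\xi$}\label{sec:limit}

\subsection{The limit process}

Let $\mathsf B_1,\mathsf B_2,\dots$ be independent standard Brownian motions. The DMPK system with $n$ particles is
\begin{equation}\label{eq:X}
dX_a^n=\beta^{-1/2}d\mathsf B_a+U_a(X^n;c^0)\,ds,\qquad X^n(0)=0,\qquad1\le a\le n,
\end{equation}
with $0<X_1^n<\dots<X_n^n$ for $s>0$. Lemma \ref{lem:eig}, applied to the isotropic model, provides a weak solution.

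Put $H(X)=\sum_a\coth(X_a-X_{a-1})$, with $X_0=0$. The drift of $\sum_aaX_a^n$ is at least $H(X^n)/C$. Hence $\int_0^SH(X^n)\,ds<\infty$ almost surely, for every $S$.

\begin{lemma}[Comparison principle]\label{lem:comp}
Let $y$ be a continuous process with $y(0)=0$ and $0<y_1<\dots<y_n$ for $s>0$. Suppose its martingale part is $\int\Sigma^{1/2}d\mathsf B$ and the drift of $y_a$ is at most $U_a(y;\tilde c(s))$, where $\tilde c\ge0$ and $\tilde c_{ab}=\tilde c_{ba}$. Suppose $\epsilon=|\tilde c-c^0|+\|\Sigma-\beta^{-1}\|$ is bounded. Then, for every $\rho>0$,
\[
|(y-X^n)^+(s)|\le\rho+\mathcal N(s)+C\int_0^s\epsilon\,\big(\rho^{-1}+H(X^n)\big)du,
\]
where $\mathcal N$ is a martingale with $\mathcal N(0)=0$ and $d\langle\mathcal N\rangle\le C\epsilon\,ds$.
\end{lemma}

\begin{proof}
The Jacobian of $U(\cdot\,;\tilde c)$ is symmetric and negative semidefinite. Its off-diagonal entries are
\[
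\tfrac12\tilde c_{ab}\big[\sinh^{-2}(x_a-x_b)-\sinh^{-2}(x_a+x_b)\big]\ge0 .
\]
Put $\zeta=y-X^n$ and let $J$ be the average of the Jacobian over the segment from $X^n$ to $y$. Then
\[
\zeta^+\cdot\big(U(y;\tilde c)-U(X^n;\tilde c)\big)=\zeta^+\cdot J\zeta^+-\zeta^+\cdot J\zeta^-\le0 .
\]
Also $|U(X^n;\tilde c)-U(X^n;c^0)|\le C\epsilon H(X^n)$ and $\|\Sigma^{1/2}-\beta^{-1/2}\|^2\le\epsilon$.

The function $\phi(\zeta)=(|\zeta^+|^2+\rho^2)^{1/2}$ has gradient $\zeta^+/\phi$, which is bounded by $1$ and has Lipschitz constant $C/\rho$. Apply It\^o's formula to mollifications of $\phi$ on $[s_0,s]$, remove the mollification, and let $s_0\to0$.
\end{proof}

With $\epsilon=0$, the lemma gives pathwise uniqueness for \eqref{eq:X}, and hence a strong solution by the Yamada--Watanabe theorem. Observe next that
\begin{equation}\label{eq:sign}
\coth(x_a-x_b)+\coth(x_a+x_b)<0\qquad\text{when }0<x_a<x_b .
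\end{equation}
So the lemma also gives $X_a^{n+1}\le X_a^n$.

\begin{definition}
Let $\cT_a^n=\cosh^{-2}X_a^n$ for $a\le n$ and $\cT_a^n=0$ for $a>n$. The limit process is the increasing limit $\cT_a(s)=\lim_n\cT_a^n(s)$. We write $\fg_k=\sum_a(\cT_a)^k$ and $\fg=\fg_1$.
\end{definition}

The law of $\cT$ depends only on $(\beta,m)$. For a summable sequence $T$ in $[0,1]$ set
\[
\Psi(T)=m\sum T_a+\Big(\sum T_a\Big)^2+\Big(\frac2\beta-1\Big)\sum T_a^2 .
\]
Apply It\^o's formula to \eqref{eq:T} with $c=c^0$ and symmetrize the double sums. The power sums of $\cT^n$ then satisfy
\begin{equation}\label{eq:g}
\begin{aligned}
d\fg&=-\Psi(\cT)\,ds+d\mathcal N_1,\qquad d\langle\mathcal N_1\rangle=\tfrac4\beta(\fg_2-\fg_3)\,ds,\\
d\fg_2&=\big(2\fg^2-4\fg\fg_2+O(\fg)\big)ds+d\mathcal N_2,\\
d\fg_3&=\big(6\fg\fg_2-3\fg_2^2-6\fg\fg_3+O(\fg)\big)ds+d\mathcal N_3 .
\end{aligned}
\end{equation}
Here the terms $O(\fg)$ are fixed linear combinations of power sums, and $d\langle\mathcal N_k\rangle\le C\fg\,ds$. By Lemma \ref{lem:mom} and dominated convergence, \eqref{eq:g} also holds for $\cT$ on $(0,\infty)$.

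\subsection{Convergence to the limit process}

We extend the finite sequence $(T_a)$ by zeros.

\begin{theorem}\label{thm:main}
Consider any sequence of models satisfying Assumption \ref{ass}, with $\beta,m,\Lambda$ fixed and $N\to\infty$. Each model can be coupled with a copy of $\cT$ so that, for every $s>0$,
\[
\E\sum_{a\ge1}\big|T_a(\xi s)-\cT_a(s)\big|\longrightarrow0 .
\]
In particular, $g(\xi s)$ converges to $\fg(s)$ in law and with all moments.
\end{theorem}

\begin{proof}
We write $T$ and $g$ for their values at time $\xi s$.

\paragraph{Step 1: the coefficients converge.}
Fix $n$ and $S$. Enlarging the probability space if necessary, write $(\cM_a(\xi s))_{a\le n}=\int\Sigma^{1/2}d\mathsf B$. By \eqref{eq:x} and \eqref{eq:sign}, Lemma \ref{lem:comp} applies to $y=(x_a(\xi s))_{a\le n}$ and $\tilde c=\xi c$. By Lemma \ref{lem:coef}, $\epsilon\le C(\eta_n+1/N)\le C$. Taking $\rho=1$ shows that $x_n(\xi s)$, and hence $1/T_n$, is tight as $N\to\infty$.

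Let $v_i$ be the rows of $\tau_\pm$, so that $\sum_i|v_i|^2=\tr K_\pm$. Proposition \ref{prop:equi} and Lemma \ref{lem:mom} give, at time $\xi s$ and for large $N$,
\begin{equation}\label{eq:rows}
\Big\|\Big(\sum_{i,j}\delta(v_i,v_j)^2\Big)^{1/2}\Big\|_2+\Big\|\sum_i\delta(v_i,v_i)\Big\|_2\le\frac{C(1+1/s)}h .
\end{equation}
A unit vector of $\cV_n^\pm$ has the form $\tau_\pm^*e$ with $|e|^2\le1/T_n$. So $T_n\eta_n$ is at most the first random variable in \eqref{eq:rows}, for one of the two signs. Thus $\eta_n(\xi s)\to0$ in probability for every $s>0$.

\paragraph{Step 2: a one-sided bound.}
The law of $X^n$ does not depend on $N$, and $H(X^n)$ is integrable on $[0,S]$. Since $\epsilon$ is bounded and tends to $0$ in measure, Lemma \ref{lem:comp} gives
\[
\sup_{s\le S}\sum_{a\le n}\big(\cT_a^n(s)-T_a(\xi s)\big)^+\to0\quad\text{in probability}.
\]
This remains true if $n=S=n_N$ tends to infinity slowly enough. Complete $\mathsf B$ with independent Brownian motions and use them to define $\cT$. This is the coupling. Since $\E\sum_a(\cT_a-\cT_a^n)\to0$, we obtain for every $s>0$
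\begin{equation}\label{eq:Z}
Z(s):=\sum_a(\cT_a-T_a)^+\to0\quad\text{in every }L^p,
\end{equation}
where we used $Z\le\fg$ and Lemma \ref{lem:mom}. Put $\Delta(s)=\E g-\E\fg$. Then $\E|T-\cT|_1=\Delta+2\E Z$. It remains to show that $\limsup_N\Delta(s)\le0$.

\paragraph{Step 3: a sum rule.}
The trace of \eqref{eq:Y} gives $\frac d{ds}\E g=-\nu^{-1}\xi\,\E\,\cC(K_+,K_-)$. We claim that
\begin{equation}\label{eq:sum}
\nu\xi\,\cC(K_+,K_-)-\cC^0(K_+,K_-)\to0\quad\text{in }L^1 .
\end{equation}
For the first sum in \eqref{eq:C}, argue as in Lemma \ref{lem:coef}, using $|\tr(K_\pm D_{\tilde z})|\le\sum_i\delta(v_i,v_i)$ and \eqref{eq:rows}.

The second sum, multiplied by $\xi$, is a bilinear form bounded by $C\|X\|_{HS}\|Y\|_{HS}$, and so is its isotropic counterpart. Restricting $K_\pm$ to $\cV_n^\pm$ changes it by at most $Cg/\sqrt n$ in Hilbert--Schmidt norm. Apply Lemma \ref{lem:coef} and Step 1 to the restrictions, then let $n\to\infty$. This proves \eqref{eq:sum}.

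In each of the three classes,
\[
\cC^0(K_+,K_-)=\tr K_+\tr K_-+\vartheta\tr K_-^2=\nu^2\Psi(T).
\]
Together with \eqref{eq:g}, this gives $\Delta'=-\E[\Psi(T)-\Psi(\cT)]+o(1)$. Here and below, $o(1)$ tends to $0$ for each $s$ and is bounded on compact subsets of $(0,\infty)$.

\paragraph{Step 4: conclusion.}
On the segment from $\cT$ to $T\vee\cT$, every partial derivative of $\Psi$ is at least $(2\fg-1)^+$. Moreover $|\Psi(T\vee\cT)-\Psi(T)|\le C(1+g+\fg)Z$. By \eqref{eq:Z},
\begin{equation}\label{eq:Delta}
\Delta'\le-\E\big[(2\fg-1)^+(g-\fg)^+\big]+o(1).
\end{equation}
For small $s$, Lemma \ref{lem:lower} shows that $2\fg-1\ge\frac3{2s}$ outside an event $\Omega_s$ of probability at most $Cs^2$. Since $\E[g\one_{\Omega_s}]\le\|g\|_4\,\PP(\Omega_s)^{3/4}\le C\sqrt s$, we get
\[
\Delta'\le-\frac3{2s}\Delta+\frac C{\sqrt s}+o(1),\qquad\text{that is,}\qquad(s^{3/2}\Delta)'\le Cs+o(1).
\]
Integrate over $[s_0,s_1]$ and use $\Delta(s_0)\le C/s_0$. Letting $N\to\infty$ and then $s_0\to0$ gives $\limsup_N\Delta(s_1)\le C\sqrt{s_1}$. By \eqref{eq:Delta}, the same bound holds for $\limsup_N\Delta(s)$ at every $s\ge s_1$. Let $s_1\to0$.

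The convergence of moments follows from Lemma \ref{lem:mom}.
\end{proof}

The metallic regime is the behavior of $\cT$ for small $s$. The constants below are the classical ones of DMPK theory \cite{MS,Bee}. The Appendix verifies that they hold for the limit process.

\begin{proposition}\label{prop:ucf}
As $s\to0$, the variable $\fg(s)-1/s$ converges in law to a Gaussian with mean $\frac13\big(1-\frac2\beta\big)-\frac m2$ and variance $\frac2{15\beta}$.
\end{proposition}

\section{Application to the Anderson model}\label{sec:and}

Let $0<\varrho<1$. On $\mathbb Z\times\{1,\dots,N\}$, with Dirichlet boundary conditions, consider
\[
(H_\varepsilon\psi)(x,y)=-\sum_\pm\big[\psi(x\pm1,y)+\varrho\,\psi(x,y\pm1)\big]+\varepsilon V(x,y)\psi(x,y).
\]
The $V(x,y)$ are independent, identically distributed and bounded, with mean $0$ and variance $1$. For $|E|<2-2\varrho$ define
\[
v(\theta)=\sqrt{4-(E+2\varrho\cos\theta)^2},\qquad\ell(E)=\int_0^\pi v\,d\theta\Big/\int_0^\pi v^{-1}d\theta .
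\]
Let $\lambda_1(\varepsilon,N)\le\dots\le\lambda_N(\varepsilon,N)$ be the nonnegative Lyapunov exponents at energy $E$. The localization length is $1/\lambda_1(\varepsilon,N)$.

\begin{theorem}\label{thm:anderson}
For all but countably many $E$ with $|E|<2-2\varrho$, and every $a\ge1$,
\[
\lim_{N\to\infty}\lim_{\varepsilon\to0}\frac{N\lambda_a(\varepsilon,N)}{\varepsilon^2}=\frac a{\ell(E)} .
\]
Moreover, there are numbers $\xi_N\sim N\ell(E)$ with the following property. The transmission eigenvalues of a sample of length $\lfloor s\xi_N\varepsilon^{-2}\rfloor$ between clean leads converge in law in $\ell^1$, as $\varepsilon\to0$ and then $N\to\infty$, to $\cT(s)$ with $(\beta,m)=(1,0)$.
\end{theorem}

\begin{proof}
The limit $\varepsilon\to0$ follows the lines of \cite{BD,VV,SS}. We recall it in order to identify the couplings.

\paragraph{Diffusion limit.}
Let $\theta_j=\pi j/(N+1)$ and $\phi_j(y)=\sqrt{2/(N+1)}\sin\theta_jy$. Define $k_j\in(0,\pi)$ by $-2\cos k_j=E+2\varrho\cos\theta_j$, so that $v_j:=2\sin k_j=v(\theta_j)$. Each $j$ has a partner $\bar j$ with wavenumber $-k_j$ and the same $\phi_j,v_j$. Expand solutions in the $2N$ waves $v_j^{-1/2}e^{ik_jx}\phi_j(y)$. Crossing the column $x$ multiplies the amplitudes by $1+i\varepsilon D_\sigma W_x$, where
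\[
(W_x)_{jl}=-\frac{e^{i(k_l-k_j)x}}{\sqrt{v_jv_l}}\sum_y\phi_j(y)\phi_l(y)V(x,y),\qquad W_xD_\sigma W_x=0 .
\]

The functions $dk_j/dE=1/v_j$, $1\le j\le N$, have distinct branch points and so are linearly independent. Hence, for $E$ outside a countable set and for all $N$, no nontrivial integer combination of $k_1,\dots,k_N$ lies in $2\pi\mathbb Z$. For such $E$, the average over $x$ of $\E[(W_x)_{jl}(W_x)_{j'l'}]$ vanishes unless $(j',l')=(l,j)$, or $(j',l')=(\bar j,\bar l)$, or both entries are diagonal.

By the invariance principle, $\varepsilon\sum_{1\le x\le t/\varepsilon^2}W_x$ converges to a Brownian motion $W$. It satisfies Assumption \ref{ass} with $\beta=1$ and $\Lambda$ independent of $N$, because for $1\le j,l\le N$,
\[
\gamma_{jl}=\gamma_{j\bar l}=\frac{\sum_y\phi_j^2\phi_l^2}{v_jv_l}=\frac{1+\frac12\delta_{jl}+\frac12\delta_{j+l,N+1}}{(N+1)v_jv_l}.
\]
The sums are martingales with uniformly bounded expected brackets. So the products of the matrices $1+i\varepsilon D_\sigma W_x$ converge in law to the solution of the corresponding It\^o equation \cite{KP}. This equation is \eqref{eq:M}, since $W_xD_\sigma W_x=0$. The products also have uniformly bounded second moments.

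\paragraph{The length $\xi$.}
If $\chi_{\bar j}=-\chi_j$ for all $j$, then $(G\chi)_j=-2\chi_j\sum_{l\le N}\gamma_{jl}$. Therefore
\[
\xi_N:=\xi=\sum_{j\le N}\Big(\sum_{l\le N}\gamma_{jl}\Big)^{-1}\sim N\ell(E).
\]
The second assertion now follows from Theorem \ref{thm:main}.

\paragraph{Lyapunov exponents.}
Choose integers $n_\varepsilon$ with $\varepsilon^2n_\varepsilon\to1$ and $e^{ik_jn_\varepsilon}\to1$ for all $j$. This is possible because a rotation of a torus returns to each neighborhood of the identity with bounded gaps. The transfer matrices of consecutive blocks of length $n_\varepsilon$ are independent and identically distributed, and their law tends to that of $M(1)$.

The top Lyapunov exponent is continuous at an irreducible law, for weak convergence with uniformly integrable logarithmic norms of the matrices and their inverses \cite{FK}. Apply this to each fundamental representation of $Sp(2N,\mathbb R)$. It gives $\varepsilon^{-2}\lambda_a(\varepsilon,N)\to\lambda_a$, and Theorem \ref{thm:lyap} concludes the proof.
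\end{proof}

\begin{remark}
Uniform profiles $f_\pm$ would give $(\frac1\pi\int_0^\pi v^{-1})^{-2}$ in place of $\ell(E)$. By the Cauchy--Schwarz inequality this is strictly smaller. So the open channels of the Anderson strip are not uniformly distributed over the modes, although its transmission eigenvalues obey the isotropic theory in the limit.
\end{remark}

\appendix
\section{Appendix}

\begin{lemma}\label{lem:mom}
Let $p\ge2$.
\begin{enumerate}
\item We have $\|\tr K_\pm(t)\|_p\le C(1+N/t)$ and $\|\fg(s)\|_p\le C(1+1/s)$.
\item Let $v,v'$ be row solutions from time $t_0$, with the same sign and of norm one at $t_0$. Then $\E[\sup_{[t_0,t_0+2h]}|v|^p\mid\F_{t_0}]\le C$. If $t_0\ge N$, the increment of $vv'^*$ over this interval has $L^1$ norm at most $C(h/N)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\tr K_-$, so that $k\le\tr K_+\le k+m$. By \eqref{eq:Y} and \eqref{eq:C}, the drift of $k$ is at most $(Ck-k^2/\Lambda)/N$. Its bracket grows at rate at most $C\|rK_-\|_{HS}^2/N\le Ck/N$. By It\^o's formula and Jensen's inequality, $y=\E k^p$ satisfies
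\[
Ny'\le C-y^{1+1/p}/C,
\]
which gives the first bound. The same argument applies to the first line of \eqref{eq:g} for $\cT^n$, with constants independent of $n$. Monotone convergence gives the bound on $\fg$.

By \eqref{eq:Y}, $|v|^2$ has nonpositive drift, and its bracket grows at rate at most $C|v|^4/N$. So it is dominated by an exponential martingale whose exponent has bracket at most $Ch/N$. Doob's inequality gives the moment bound. By \eqref{eq:Y} and \eqref{eq:cov}, the drift of $vv'^*$ is at most $C|v||v'|(k+m)/N$ in modulus, and its bracket grows at rate at most $C|v|^2|v'|^2/N$. The last assertion follows.
\end{proof}

\begin{lemma}\label{lem:lower}
For $0<\theta<1$ and small $s$, we have $\PP\big(\inf_{0<u\le s}\fg(u)<\theta/s\big)\le C_\theta s^2$.
\end{lemma}

\begin{proof}
It suffices to prove this for $\fg^{(n)}=\sum_a\cT_a^n\le\fg$ with $n$ large. Stop $1/\fg^{(n)}$, which starts at $1/n$, when it reaches $s/\theta$. By \eqref{eq:g}, until then its drift is at most $1+C_\theta s$ and its bracket grows at rate at most $C_\theta s^3$. To reach $s/\theta$ before time $s$, its martingale part must exceed $s/C_\theta$. By Doob's inequality this has probability at most $C_\theta s^2$.
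\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ucf}]
Since $\Psi(\cT)\ge\fg^2-\fg/2$, Jensen's inequality and \eqref{eq:g} give $\E\fg(s)\le(1+o(1))/s$. With Lemmas \ref{lem:lower} and \ref{lem:mom}, it follows that $s\fg(s)\to1$ in every $L^p$.

Integrate $d(s^4\fg_2)$ and then $d(s^6\fg_3)$ from $0$, using \eqref{eq:g}. The drifts are $(2+o(1))s^2$ and $(\frac83+o(1))s^4$ in $L^1$. The martingales are $O(s^4)$ and $O(s^6)$ in $L^2$. Hence $s\fg_2\to\frac23$ and $s\fg_3\to\frac8{15}$.

By Lemma \ref{lem:lower}, $\fg(0+)=\infty$ almost surely. It\^o's formula gives
\[
\frac1{\fg(s)}-s=\int_0^s\Big[\frac m\fg+\Big(\frac2\beta-1\Big)\frac{\fg_2}{\fg^2}+\frac4\beta\,\frac{\fg_2-\fg_3}{\fg^3}\Big]du-\int_0^s\frac{d\mathcal N_1}{\fg^2}.
\]
With probability tending to one, $\fg\ge1/(2s)$ on $(0,s]$. So bounded convergence applies after the substitution $u=su'$. In probability, the first integral divided by $s^2$ tends to $\frac m2+\frac13(\frac2\beta-1)$. The bracket of the second, divided by $s^4$, tends to $\frac1\beta(\frac23-\frac8{15})=\frac2{15\beta}$. The martingale central limit theorem and the identity $\fg-1/s=-(s\fg)\,s^{-2}(1/\fg-s)$ finish the proof.
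\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBD} S. Bachmann, M. Butz, and W. De Roeck, \emph{Disordered quantum wires: microscopic origins of the DMPK theory and Ohm's law}, J. Stat. Phys., 148 (2012).
\bibitem{BD} S. Bachmann and W. De Roeck, \emph{From the Anderson model on a strip to the DMPK equation and random matrix theory}, J. Stat. Phys., 139 (2010).
\bibitem{Bal} G. Bal, \emph{Topological protection of perturbed edge states}, arXiv:1709.00605.
\bibitem{BCW} G. Bal, B. Chen, and Z. Wang, \emph{Long time asymptotics of mixed-type Kimura diffusions}, arXiv:2210.10037.
\bibitem{Bee} C. W. J. Beenakker, \emph{Random-matrix theory of quantum transport}, Rev. Mod. Phys., 69 (1997).
\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.
\bibitem{BF} P. W. Brouwer and K. Frahm, \emph{Quantum transport in disordered wires: equivalence of the one-dimensional $\sigma$ model and the Dorokhov--Mello--Pereyra--Kumar equation}, Phys. Rev. B, 53 (1996).
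\bibitem{CB} J. T. Chalker and M. Bernhardt, \emph{Scattering theory, transfer matrices, and Anderson localization}, Phys. Rev. Lett., 70 (1993).
\bibitem{Cha} S. Chandrasekhar, \emph{Radiative Transfer}, Dover, 1960.
\bibitem{Dor} O. N. Dorokhov, \emph{Transmission coefficient and the localization length of an electron in $N$ bound disordered chains}, JETP Lett., 36 (1982).
\bibitem{EL} K. B. Efetov and A. I. Larkin, \emph{Kinetics of a quantum particle in a long metallic wire}, Sov. Phys. JETP, 58 (1983).
\bibitem{FGPS} J.-P. Fouque, J. Garnier, G. Papanicolaou, and K. S{\o}lna, \emph{Wave Propagation and Time Reversal in Randomly Layered Media}, Springer, 2007.
\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math., 46 (1983).
\bibitem{KSO} E. Khalaf, M. A. Skvortsov, and P. M. Ostrovsky, \emph{Semiclassical electron transport at the edge of a two-dimensional topological insulator: interplay of protected and unprotected modes}, arXiv:1511.02227.
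\bibitem{KP} T. G. Kurtz and P. Protter, \emph{Weak limit theorems for stochastic integrals and stochastic differential equations}, Ann. Probab., 19 (1991).
\bibitem{LSS} A. W. W. Ludwig, H. Schulz-Baldes, and M. Stolz, \emph{Lyapunov spectra for all symmetry classes of quasi-one-dimensional disordered systems of non-interacting Fermions}, arXiv:1212.0322.
\bibitem{MPK} P. A. Mello, P. Pereyra, and N. Kumar, \emph{Macroscopic approach to multichannel disordered conductors}, Ann. Physics, 181 (1988).
\bibitem{MS} P. A. Mello and A. D. Stone, \emph{Maximum-entropy model for quantum-mechanical interference effects in metallic conductors}, Phys. Rev. B, 44 (1991).
\bibitem{MK} K. A. Muttalib and J. R. Klauder, \emph{Generalized Fokker--Planck equation for multichannel disordered quantum conductors}, Phys. Rev. Lett., 82 (1999).
\bibitem{Ram} S. Ramasubramanian, \emph{Hitting of submanifolds by diffusions}, Probab. Theory Related Fields, 78 (1988).
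\bibitem{Rog} L. C. G. Rogers, \emph{Fluid models in queueing theory and Wiener--Hopf factorization of Markov chains}, Ann. Appl. Probab., 4 (1994).
\bibitem{RS} R. A. R\"omer and H. Schulz-Baldes, \emph{The random phase property and the Lyapunov spectrum for disordered multi-channel systems}, arXiv:0910.5808.
\bibitem{SS} C. Sadel and H. Schulz-Baldes, \emph{Random Lie group actions on compact manifolds: a perturbative analysis}, Ann. Probab., 38 (2010).
\bibitem{SB} H. Schulz-Baldes, \emph{Perturbation theory for Lyapunov exponents of an Anderson model on a strip}, Geom. Funct. Anal., 14 (2004).
\bibitem{VV} B. Valk\'o and B. Vir\'ag, \emph{Random Schr\"odinger operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc., 366 (2014).
\end{thebibliography}

\end{document}
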